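\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\Ch}{\mathsf{C}}
\newcommand{\Sh}{\mathsf{S}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\hD}{\widehat{\Delta}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Isospectrality]{Isospectrality and commensurability of hyperbolic 3-manifolds of bounded volume}
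\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

All hyperbolic 3-manifolds in this paper are complete, orientable and of finite volume. They are counted up to isometry, and isometries may reverse orientation.

Two such manifolds will be called {\em isospectral} if at least one of the following holds: they are closed and their Laplacians on functions have the same eigenvalues, or their primitive closed geodesics have the same real lengths. Multiplicities are counted in both cases. Examples come from the arithmetic construction of Vign\'eras \cite{Vi} and from the covering construction of Sunada \cite{Su}. Both produce {\em commensurable} manifolds, that is, manifolds with a common finite cover. Reid has asked whether isospectral hyperbolic manifolds are always commensurable (see \cite{Re2, FM}). He proved this for arithmetic 2- and 3-manifolds \cite{Re1}, and the arithmetic case was taken much further in \cite{CHLR, PrR}. In higher rank the analogous statement is false \cite{LSV}. For non-arithmetic 3-manifolds we know of no general positive result. Futer and Millichap \cite{FM} have built incommensurable pairs whose length spectra agree up to any given length.

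Our aim is to answer the question for all but finitely many pairs below any bound on the volume, and to identify the isospectral pairs that occur. Because of Dehn filling there are infinitely many manifolds below such a bound, and all but finitely many of them are non-arithmetic.

We need one definition. Subgroups $H$ and $H'$ of a finite group $G$ are {\em almost conjugate} if each element of $G$ has as many fixed points on $G/H$ as on $G/H'$. We say that $N$ and $N'$ are a {\em Sunada pair} for $G$ if $G$ acts by isometries on a hyperbolic 3-manifold $\widetilde N$, and $N=\widetilde N/H$ and $N'=\widetilde N/H'$ for almost conjugate subgroups which act freely. The group $G$ itself need not act freely or preserve orientation. The main result is a converse to Sunada's theorem.

\begin{thm}\label{thm:main}
For every $v>0$ there is a constant $c$ such that, with finitely many exceptions, any two isospectral hyperbolic 3-manifolds of volume at most $v$ are a Sunada pair for a group of order at most $c$. In particular, they are commensurable.
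\end{thm}

Recall that $\HH^3/\Gamma$ has {\em no hidden symmetries} if $\Gamma$ is normal in its commensurator in $\PSL_2(\C)$.

\begin{cor}\label{cor:main}
Fix $v>0$. For all but finitely many closed hyperbolic 3-manifolds $N$ of volume at most $v$, and for every closed hyperbolic $N'$ with the same Laplace spectrum on functions,
\begin{enumerate}
\item $N$ and $N'$ have the same spectrum on $p$-forms for every $p$;
\item if $N$ has no hidden symmetries, then $N'$ is isometric to $N$.
\end{enumerate}
\end{cor}

Part (2) is a three-dimensional counterpart of Wolpert's theorem \cite{Wo} that a generic Riemann surface is determined by its spectrum. Part (1) should be compared with the arithmetic 3-orbifolds of Bartel and Page \cite{BaP}, which are isospectral on functions but not on 1-forms.

For commensurability alone, multiplicities are not needed.

\begin{thm}\label{thm:sets}
For every $v>0$, with finitely many exceptions, any two hyperbolic 3-manifolds of volume at most $v$ with the same set of lengths of primitive closed geodesics are commensurable.
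\end{thm}

For surgeries on a knot we obtain spectral rigidity with no assumption on symmetries. We write $M(r)$ for the filling of a 1-cusped manifold $M$ along the slope $r$.

\begin{thm}\label{thm:knots}
Let $M$ be a hyperbolic knot complement in $S^3$, or any 1-cusped hyperbolic 3-manifold whose fundamental group is generated by parabolic elements. For all but finitely many $r$, every closed hyperbolic 3-manifold with the same Laplace spectrum as $M(r)$ is isometric to $M(r)$.
\end{thm}

The closest earlier results concern the figure-eight knot. Its complement is spectrally determined \cite{GR}, and an infinite sequence of its fillings is determined by volume alone \cite{HM}. In \S\ref{sec:examples} we show that the hypothesis on the fundamental group cannot be dropped, and that there are infinitely many non-isometric Sunada pairs of bounded volume.

Our proofs use compactness and give no control on the finitely many exceptions. Reid's question remains open for those pairs.

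The setting comes from the work of Petersen and Reid \cite{PR} on gonality. They obtain bounds independent of a filling slope by working on the varieties of the unfilled manifold. There the Cayley--Hamilton theorem turns the slope into an exponent of the peripheral eigenvalues, and all the other algebraic data stay fixed. We also work with the unfilled manifolds. First we place a sequence of isospectral pairs on the fixed variety of the two unfilled manifolds. This yields a deformation of two cusped groups along which their lengths stay equal (\S\ref{sec:filling}). Then we study words containing two long peripheral elements. The way the length of such a word varies under the deformation reveals the two exponents (\S\ref{sec:excursions}). This allows us to recover the pattern of cusps from the unmarked spectrum (\S\ref{sec:iso}).

\section{Acknowledgements}

Besides the setting of \cite{PR}, three earlier ideas are used. Passing from coincidences of lengths to identities on an analytic set is the starting point of Wolpert's argument \cite{Wo}. Reading commensurability from horoball patterns is the method of Goodman, Heard and Hodgson \cite{GHH}. That a sufficiently simple spectrum on a common quotient forces almost conjugacy is the principle behind generic converses to Sunada's theorem, such as that of Pesce \cite{Pe}.

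\section{Deformed Lattices and Preliminary Lemmas}\label{sec:prelim}

\subsection{Preliminaries}

Let $\ell(g)$ be the translation length of $g\in\PSL_2(\C)$. It is twice the logarithm of the spectral radius of $g$, and
\begin{equation}\label{eq:length}
4\cosh(\ell(g)/2)=|\tr g+2|+|\tr g-2|.
\end{equation}
We call $g$ loxodromic if $\ell(g)>0$. On the set of loxodromic elements $\ell$ is real analytic. For $N=\HH^3/\Gamma$ and $l>0$ put
\begin{equation}\label{eq:weight}
W_N(l)=\sum_{[g]\,:\,\ell(g)=l}\ell(g_0)\,w(g),
\end{equation}
where $[g]$ runs over conjugacy classes of $\Gamma$ and $g_0$ is the primitive root of $g$. If $N$ is closed and $w(g)=|\tr^2g-4|^{-1}$, then the Laplace spectrum determines $W_N$, by the Selberg trace formula (see \cite{EGM}, Chapter 5). If $w=1$, then the primitive length spectrum determines $W_N$. So isospectral manifolds satisfy $W_N=W_{N'}$ for one of these two choices of $w$. This is all that we use about them.

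The next lemma replaces a sequence of points by an arc.

\begin{lemma}\label{lem:arc}
Let $z_n\to z_\infty$ be points of a real algebraic set $R$. Let $\mathcal E$ be a countable family of germs at $z_\infty$ of real analytic semialgebraic functions. After passing to a subsequence, there is a real analytic arc $z(t)$ in $R$ with $z(0)=z_\infty$ such that each $f\in\mathcal E$ satisfies one of the following:
\begin{enumerate}
\item $f(z(t))\equiv0$, and $f(z_n)=0$ for all large $n$;
\item $f(z(t))\not\equiv0$, and $f(z_n)\neq0$ for all large $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a subsequence whose Zariski closure $Z$ is minimal. Then $Z$ is irreducible, and each proper algebraic subset of $Z$ contains $z_n$ for only finitely many $n$. Let $\pi:\widetilde Z\to Z$ be a resolution of singularities over $\R$ \cite{Hi}. For large $n$ the point $z_n$ lifts to a real point of $\widetilde Z$. As $\pi$ is proper, we may assume that the lifts converge to a real point $\tilde z$.

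In an analytic chart centred at $\tilde z$, choose a line through $\tilde z$ on which none of the non-zero germs $f\circ\pi$ vanishes identically. Each germ excludes a set of directions of measure zero, so this is possible. Let $z(t)$ be the image of the line. If $f\circ\pi$ is the zero germ, then (1) holds. Otherwise its zero set near $\tilde z$ is semialgebraic of dimension less than $\dim Z$. The image of this set lies in a proper algebraic subset of $Z$ (see \cite{BCR}, \S2.8), and (2) holds.
\end{proof}

\subsection{Deformed Lattices}

Let $\OO$ be the ring of convergent complex power series in $t$. We evaluate its elements at small real $t$. Let $\sigma$ denote conjugation of the coefficients, and put
\[\PSL_2(\OO)=\SL_2(\OO)/\{\pm I\},\qquad \GG=\PSL_2(\OO)\rtimes\langle\sigma\rangle.\]
An element $g\in\GG$ is a germ of a path $g(t)$ in $\Isom(\HH^3)$. The group $\GG$ acts on $\mathfrak{sl}_2(\OO)$ by conjugation, and we write $g\cdot X$ for this action.

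\begin{definition}
A {\em deformed lattice} is a subgroup $\Delta\subset\PSL_2(\OO)$ which $g\mapsto g(0)$ maps isomorphically onto a lattice of $\PSL_2(\C)$. Torsion is allowed. We call $g\in\Delta$ loxodromic or parabolic if $g(0)$ is so. The {\em length function} of a loxodromic element $g$ is the analytic germ $\ell_g(t)=\ell(g(t))$.
\end{definition}

Since $\Delta$ is finitely generated, its elements converge on a common disc. If $\Delta$ is torsion-free and $l$ is a germ, we define $W_\Delta(l)$ as in \eqref{eq:weight}. The sum is now over the classes with $\ell_g=l$, and the summands are evaluated at $t=0$.

By the Cayley--Hamilton theorem each $X\in\mathfrak{sl}_2(\OO)$ satisfies $X^2=qI$ with $q=-\det X$. Therefore
\begin{equation}\label{eq:CH}
\exp X=\Ch(q)I+\Sh(q)X,\qquad \Ch(q)=\cosh\sqrt q,\quad \Sh(q)=\frac{\sinh\sqrt q}{\sqrt q}.
\end{equation}
This resembles the formula used in \cite{PR} for the powers of a peripheral matrix, but allows arbitrary exponents. From $\Sh(q)=\prod_{n\geq1}(1+q/\pi^2n^2)$ we see that
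\begin{equation}\label{eq:logS}
\log\Sh(q)=\sum_{k\geq1}\alpha_kq^k\quad\text{with every }\alpha_k\text{ real and non-zero.}
\end{equation}

A {\em cusp} of $\Delta$ will mean a parabolic fixed point of the lattice at $t=0$. The parabolic elements fixing a cusp form, with the identity, a copy of $\Z^2$. Lift them to matrices which are unipotent at $t=0$ and take logarithms. We get an additive group $\Lambda\subset\mathfrak{sl}_2(\OO)$, the {\em peripheral lattice} of the cusp. Its non-zero elements commute and are non-zero at $t=0$, so they differ by units of $\OO$. Their determinants therefore vanish to the same order at $t=0$. This number in $\{1,2,\dots,\infty\}$ is the {\em order} of the cusp. For $X\in\Lambda$ we write $\|X\|$ for the norm of $X(0)$.

{\em In the rest of this section, and in \S\ref{sec:excursions} and \S\ref{sec:iso}, an integer $e\geq1$ is fixed and all cusps of all deformed lattices have order at least $e$.}

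\begin{definition}
If a cusp has order exactly $e$, then its peripheral lattice lies in $\OO V$ for some $V\in\mathfrak{sl}_2(\OO)$ with $V(0)\neq0$ and $V^2=t^eI$. This $V$ is unique up to sign, and we call it a {\em cusp vector}. Let $\VV(\Delta)$ be the set of all cusp vectors of $\Delta$. A {\em copy} of $\VV(\Delta)$ is a set $A\cdot\VV(\Delta)=\VV(A\Delta A^{-1})$ with $A\in\GG$.
\end{definition}

The set $\VV(\Delta)$ is invariant under $\Delta$ and under $V\mapsto-V$. It does not change on passing to a subgroup of finite index. We say that $U$ and $V$ are {\em apart} if the nilpotent matrices $U(0)$ and $V(0)$ have different kernels. Two elements of $\VV(\Delta)$ are apart unless $U=\pm V$.

\subsection{Key Lemmas}

\begin{lemma}\label{lem:pairs}
Let $\Delta$ be a deformed lattice with $\VV=\VV(\Delta)$ non-empty.
\begin{enumerate}
\item If $U$ and $V$ are apart, only finitely many copies of $\VV$ contain both.
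\item The stabilizer $\hD$ of $\VV$ in $\GG$ contains $\Delta$ with finite index, and $\Delta^+=\hD\cap\PSL_2(\OO)$ is a deformed lattice.
\end{enumerate}
\end{lemma}

\begin{proof}
We show that the $A\in\GG$ with $U,V\in A\cdot\VV$ form finitely many cosets $A\Delta$. Since we may also consider $\sigma\cdot U$ and $\sigma\cdot V$, it is enough to treat $A\in\PSL_2(\OO)$.

Attach to $\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$ the horoball above height one, and extend this equivariantly to all non-zero nilpotent matrices. The signed distance between the horoballs of $U(0)$ and $V(0)$ is $\log|\tr U(0)V(0)|$. The horoballs of $\VV$ are centred at cusps and form finitely many $\Delta$-orbits. So $\VV$ contains only finitely many $\Delta$-orbits of pairs at a given distance. The pair $(A^{-1}\cdot U,A^{-1}\cdot V)$ lies in one of these. It determines $A$, because only scalars commute with both $U$ and $V$.

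This proves (1). Taking $U,V\in\VV$ shows that $[\hD:\Delta]$ is finite. The kernel of $g\mapsto g(0)$ on $\Delta^+$ is then finite, and it is trivial because the kernel on $\PSL_2(\OO)$ is torsion-free.
\end{proof}

\begin{lemma}\label{lem:cover}
Let $\Delta$ and $\Delta'$ be deformed lattices and let $V\in\VV(\Delta)$. Suppose that finitely many copies of $\VV(\Delta')$ cover all but finitely many elements of the orbit $\Delta\cdot V$. Then one of these copies equals $\VV(\Delta)$.
\end{lemma}

\begin{proof}
Let $\UU_1,\dots,\UU_s$ be a minimal subfamily which covers all but finitely many elements of the orbit, and let $k$ be the number of elements missed. The orbit is infinite, so $s\geq1$.

Suppose that there are $g_n\in\Delta$ with the $g_n\cdot\UU_1$ pairwise distinct. Pass to a subsequence along which each sequence $g_n\cdot\UU_j$ is either constant or has pairwise distinct terms. For every $n$ the sets $g_n\cdot\UU_j$ together miss exactly $k$ elements of the orbit. By minimality, the constant ones together miss infinitely many. Choose $k+s+1$ of these missed elements which are pairwise apart. By Lemma~\ref{lem:pairs}(1), for large $n$ each non-constant $g_n\cdot\UU_j$ contains at most one of them. Then more than $k$ of them are uncovered, a contradiction.

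So a finite index subgroup of $\Delta$ preserves $\UU_1=\VV(A\Delta'A^{-1})$. By Lemma~\ref{lem:pairs}(2), a smaller finite index subgroup lies in $A\Delta'A^{-1}$. It has finite index there too, since it is a lattice at $t=0$. Hence $\UU_1=\VV(\Delta)$.
\end{proof}

\section{Dehn Filling and Representation Varieties}\label{sec:filling}

\subsection{}
We use the theory of J{\o}rgensen and Thurston in the following form (see \cite{Th}, Chapters 5 and 6, and \cite{BP}, Chapter E). Any sequence of hyperbolic 3-manifolds of bounded volume has a subsequence $N_n=\HH^3/\Gamma_n$ obtained from one hyperbolic manifold $M=\HH^3/\Gamma$ by filling a fixed, possibly empty, set of cusps along slopes which tend to infinity. The cores of the fillings are closed geodesics whose lengths tend to zero. After conjugation, the induced epimorphisms $\rho_n:\Gamma\to\Gamma_n$ converge to the inclusion of $\Gamma$, and $\Gamma_n\to\Gamma$ geometrically. In particular, for each compact set in $\PSL_2(\C)$ there is a finite $F\subset\Gamma$ such that $\rho_n(F)$ contains every element of $\Gamma_n$ in that compact set, for all large $n$.

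The following consequence is well known.

\begin{lemma}\label{lem:geodesics}
For each $l>0$ there is a finite set of loxodromic elements of $\Gamma$ whose images, for large $n$, represent every loxodromic class of $\Gamma_n$ of length at most $l$ other than the powers of the cores. Two given non-conjugate loxodromic elements of $\Gamma$ have non-conjugate images for large $n$, and a given primitive loxodromic element has primitive image for large $n$.
\end{lemma}

\begin{proof}
For a small fixed $\epsilon$ and large $n$, the $\epsilon$-thin part of $N_n$ consists of cusps and of tubes about the cores, and the $\epsilon$-thick part has bounded diameter. A closed geodesic which does not cover a core meets the thick part. If its length is at most $l$, it is therefore represented in a fixed compact set, and so by an element of $\rho_n(F)$. The parabolic elements of $F$ can be discarded, as their loxodromic images are powers of cores.

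For fixed loxodromic $g,g'\in\Gamma$ the axes of $\rho_n(g)$ and $\rho_n(g')$ converge. So the roots of $\rho_n(g)$ lie in a fixed compact set. After multiplication by a power of $\rho_n(g)$, so does any element conjugating $\rho_n(g)$ to $\rho_n(g')$. These elements come from a finite subset of $\Gamma$. A commutation or conjugacy relation which holds under $\rho_n$ for infinitely many $n$ holds in $\Gamma$, and the second assertion follows.
\end{proof}

\subsection{}\label{sec:setup}
Now let $N_n$ and $N_n'$ be two such sequences, with limits $M=\HH^3/\Gamma$ and $M'=\HH^3/\Gamma'$. Assume that at least one cusp of $M$ or $M'$ is filled. The inclusions of $\Gamma$ and $\Gamma'$ lift to $\SL_2(\C)$, and so do all nearby representations \cite{Cu}. We obtain a convergent sequence
\[z_n=(\rho_n,\rho_n')\in R=\mathrm{Hom}(\Gamma,\SL_2(\C))\times\mathrm{Hom}(\Gamma',\SL_2(\C)).\]
We regard $R$ as a real algebraic set. It does not depend on the slopes.

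Apply Lemma~\ref{lem:arc} to the following functions: all integer polynomials in the real coordinates of $R$, and all differences $\cosh(\ell(g)/2)-\cosh(\ell(g')/2)$ with $g,g'$ loxodromic elements of $\Gamma$ or $\Gamma'$. The latter are semialgebraic by \eqref{eq:length}. The resulting arc is a pair of representations into $\SL_2(\OO)$. Their images in $\PSL_2(\OO)$ are torsion-free deformed lattices $\Delta\cong\Gamma$ and $\Delta'\cong\Gamma'$.

\begin{prop}\label{prop:deform}
With this notation the following hold.
\begin{enumerate}
\item Some cusp of $\Delta$ or $\Delta'$ has finite order.
\item If $N_n$ and $N_n'$ have the same set of primitive lengths for all $n$, then $\Delta$ and $\Delta'$ have the same set of length functions.
\item If $W_{N_n}=W_{N_n'}$ for all $n$, with a fixed choice of $w$, then $W_\Delta=W_{\Delta'}$.
\end{enumerate}
\end{prop}

\begin{proof}
A non-trivial peripheral element of a filled cusp becomes a non-zero power of the core for large $n$. Its squared trace is not $4$ at $z_n$, so it is not identically $4$ on the arc. This gives (1).

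For (2), let $g\in\Gamma$ be primitive and loxodromic. For large $n$ there is a primitive geodesic in $N_n'$ of length $\ell(\rho_n(g))$, and it is too long to be a core. By Lemma~\ref{lem:geodesics} there is one loxodromic $g'\in\Gamma'$ with $\ell(\rho_n'(g'))=\ell(\rho_n(g))$ for infinitely many $n$. Hence $\ell_{g'}=\ell_g$. The same follows for powers, and with $\Delta$ and $\Delta'$ exchanged.

For (3), let $l$ be the length function of an element of $\Delta$ or $\Delta'$, and let $l_n$ be the length of that element at $z_n$. Each core contributes at most two terms to $W_{N_n}(l_n)$. These tend to zero, since $\ell(g_0)\to0$ while $w$ stays bounded. By Lemmas~\ref{lem:geodesics} and~\ref{lem:arc}, the other terms correspond bijectively, for large $n$, to the terms of $W_\Delta(l)$, and they converge to them. Thus $W_{N_n}(l_n)\to W_\Delta(l)$, and likewise $W_{N_n'}(l_n)\to W_{\Delta'}(l)$.
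\end{proof}

We can also return from the arc to the fillings.

\begin{prop}\label{prop:specialize}
Suppose that $A\in\GG$, and that $\Delta$ and $A\Delta'A^{-1}$ have finite index in a group $\hD\subset\GG$. Then for large $n$ there is a homomorphism $\hat\rho_n:\hD\to\Isom(\HH^3)$ which maps $\Delta$ onto $\Gamma_n$ and $A\Delta'A^{-1}$ onto a conjugate of $\Gamma_n'$.
\end{prop}

\begin{proof}
Identify $\Gamma$ with $\Delta$ and $\Gamma'$ with $A\Delta'A^{-1}$. Let $\Delta_0$ be a finite index normal subgroup of $\hD$ contained in both. Let $(\rho_t,\rho_t')$ be the arc. For $a\in\hD$ and $g\in\Delta_0$, the function $\tr^2\rho_t(aga^{-1})$ equals $\tr^2\rho_t(g)$ or its complex conjugate, according as $a$ lies in $\PSL_2(\OO)$ or not. The same holds for $\tr^2\rho_t'(g)$, according to $A$. These are integer polynomial identities on $R$, and by the Hilbert basis theorem finitely many of them imply the rest. So they all hold at $z_n$ for large $n$.

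An irreducible representation into $\PSL_2(\C)$ is determined up to conjugacy by its squared traces \cite{HP}. So after conjugating $\rho_n'$ by an isometry we have $\rho_n'=\rho_n$ on $\Delta_0$. Also, for each $a\in\hD$ there is an isometry $\hat\rho_n(a)$ which conjugates $\rho_n(g)$ to $\rho_n(aga^{-1})$ for all $g\in\Delta_0$. It is unique, since the lattice $\rho_n(\Delta_0)$ has trivial centralizer. By uniqueness $\hat\rho_n$ is a homomorphism extending both $\rho_n$ and $\rho_n'$.
\end{proof}

\section{Excursions into cusps}\label{sec:excursions}

We now estimate how the length of a closed geodesic changes under a deformation. The main term comes from its excursions into the cusps.

\begin{lemma}\label{lem:excursion}
Let $\Delta$ be a deformed lattice, and choose one cusp in each $\Delta$-orbit. There are constants $K,\delta>0$ and a finite set $F\subset\Delta$ such that every loxodromic $g\in\Delta$ is conjugate in $\Delta$ to a product
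\[k_1\cdots k_m,\qquad k_i=f_i\exp(X_i)f_i',\]
with the following properties. Here $f_i,f_i'\in F$, each $X_i$ is zero or lies in the peripheral lattice of a chosen cusp, and $q_i=-\det X_i$.
\begin{enumerate}
\item We have $\ell_g(0)=d_1+\dots+d_m$, where $d_i\geq\delta$ and $|d_i-2\log(1+\|X_i\|)|\leq K$.
\item If $0\leq t\leq\delta$ and $|q_i(t)|\leq\delta$ for all $i$, then $g(t)$ is loxodromic and
\[\Big|\ell(g(t))-\ell(g(0))-2\sum_{i=1}^m\log|\Sh(q_i(t))|\Big|\leq Km\sqrt t.\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Delta$ act on $\HH^3$ through its values at $t=0$, and let $o$ be the point fixed by $\mathrm{SU}(2)$. All implied constants depend only on $\Delta$. Let $\Omega$ be the complement of an invariant family of disjoint open horoballs, one at each cusp, so that $\Omega/\Delta$ is compact. Let $d>0$ be the least length of a loxodromic element.

On the circle obtained as the quotient of the axis of $g$ by $\langle g\rangle$, choose a maximal $d$-separated subset of the points that come from $\Omega$. Lift it to consecutive points $y_i$ of the axis, with $y_m=gy_0$. Let $d_i\geq d$ be the distance from $y_{i-1}$ to $y_i$. By maximality, either $d_i\leq2d$, or both $y_{i-1}$ and $y_i$ are within distance $d$ of the boundary of one horoball.

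Choose $g_i\in\Delta$ with $g_io$ at bounded distance from $y_i$ and with $g_m=gg_0$. Put $k_i=g_{i-1}^{-1}g_i$, so that $k_1\cdots k_m=g_0^{-1}gg_0$. If $d_i\leq 2d$, then $k_i$ lies in a fixed finite set. Otherwise $k_i$ has the stated form, because the parabolic elements at a cusp act cocompactly on its horosphere. In both cases $d_i$ is within a constant of the distance from $o$ to $\exp(X_i(0))o$. This gives (1).

Choose $Q_i\in\SL_2(\C)$ taking $o$ to $y_i$ and the oriented geodesic $(0,\infty)$ to the oriented axis of $g$, with $Q_m=g(0)Q_0$. The matrices $R_i=g_i(0)^{-1}Q_i$ lie in a fixed compact set. Up to sign, $R_m=R_0$ and
\[R_{i-1}^{-1}k_i(0)R_i=\diag(\lambda_i,\lambda_i^{-1}),\qquad|\lambda_i|=\exp(d_i/2)\asymp1+\|X_i\|.\]
Writing $X_i$ in a basis of its lattice gives $X_i(t)=X_i(0)+O(t\|X_i\|)$ and $q_i(t)=O(t\|X_i\|^2)$. If $|q_i(t)|\leq1$, then $|q_i(t)|\leq|q_i(t)|^{1/2}=O(\sqrt t\,\|X_i\|)$. So by \eqref{eq:CH}
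\[\frac{\exp X_i(t)}{\Sh(q_i(t))}=I+X_i(0)+O\big(\sqrt t\,\|X_i\|\big).\]
Since $I+X_i(0)=\exp X_i(0)$, it follows that
\[R_{i-1}^{-1}k_i(t)R_i=\lambda_i\,\Sh(q_i(t))\,B_i,\qquad B_i=\diag(1,\lambda_i^{-2})+O(\sqrt t).\]
We have $|\lambda_i^{-2}|\leq\exp(-d)<1$. So for small $t$ each $B_i$ maps the cone $\{(\xi,\eta):|\eta|\leq|\xi|\}$ into itself, and multiplies $|\xi|$ there by $1+O(\sqrt t)$. The cone spans $\C^2$, so $B_1\cdots B_m$ has spectral radius $\exp O(m\sqrt t)$. This is the estimate in (2). As $\ell(g(0))\geq md$, the estimate shows that $\ell(g(t))>0$ once $\delta$ is small enough.
\end{proof}

We will test the spectrum on elements with exactly two long excursions.

\begin{definition}\label{def:family}
Let $V_1,V_2\in\VV(\Delta)$ and $h\in\Delta$, with $V_2$ apart from both $V_1$ and $h\cdot V_1$. Let $\Lambda_j$ be a finite index subgroup of the peripheral lattice of $V_j$. The map $zV_j\mapsto z(0)$ identifies $\Lambda_j$ with a lattice in $\C$. The assignment $z(0)\mapsto z$ extends to a real linear map $z_j:\C\to\OO$. The {\em family} with these data is
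\[\gamma(x)=\exp\big(z_2(x_2)V_2\big)\,h\,\exp\big(z_1(x_1)V_1\big),\qquad x=(x_1,x_2)\in\C^2.\]
We call $\Lambda=\Lambda_1\times\Lambda_2\subset\C^2$ the lattice of the family. For $x\in\Lambda$ we have $\gamma(x)\in\Delta$.
\end{definition}

Fix a lift of $h$ to $\SL_2(\OO)$. As $V_1(0)$ and $V_2(0)$ have rank one, the apartness condition says exactly that $\kappa=\tr(V_1V_2h)(0)$ is non-zero. Put $\Ch_j=\Ch(z_j^2t^e)$ and $\Sh_j=\Sh(z_j^2t^e)$. By \eqref{eq:CH},
\begin{equation}\label{eq:trace}
\begin{split}
\tr\gamma(x)={}&z_1z_2\Sh_1\Sh_2\tr(V_1V_2h)+z_1\Sh_1\Ch_2\tr(V_1h)\\
&+z_2\Ch_1\Sh_2\tr(V_2h)+\Ch_1\Ch_2\tr h.
\end{split}
\end{equation}
The four traces on the right do not depend on $x$. Write $\tr\gamma(x)=\sum T_m(x)t^m$. Then $T_m$ is a polynomial in $x_1,\bar x_1,x_2,\bar x_2$ of degree at most $2+2\lfloor m/e\rfloor$. The polynomial $T_0$ is $\kappa x_1x_2$ plus a complex affine function of $x$.

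\begin{lemma}\label{lem:taylor}
For $k\geq1$ let $c_k(x)$ be the coefficient of $t^{ek}$ in the length function of $\gamma(x)$. Then $F_k(y,\epsilon)=\epsilon^{2k}c_k(y/\epsilon)$ extends real analytically to a neighbourhood of $(\C^*)^2\times\{0\}$, and
\[F_k(y,0)=\alpha_k\big(y_1^{2k}+\bar y_1^{2k}+y_2^{2k}+\bar y_2^{2k}\big).\]
\end{lemma}

\begin{proof}
An element of large trace $T$ has length $2\re\varphi(T)$, where $\varphi(T)-\log T$ is holomorphic at $\infty$ and vanishes there. By the chain rule, the coefficient of $t^{ek}$ in $\varphi(\tr\gamma(x))$ is a linear combination of the terms
\[T_0^r\varphi^{(r)}(T_0)\prod_{i=1}^r\frac{T_{m_i}}{T_0},\qquad m_i\geq1,\quad m_1+\dots+m_r=ek.\]
Put $x=y/\epsilon$. The first factor is analytic at $\epsilon=0$, where it has the same value as it would for $\varphi=\log$. Each $\epsilon^{2\lfloor m_i/e\rfloor}T_{m_i}/T_0$ is analytic too, and $\sum\lfloor m_i/e\rfloor\leq k$. So $F_k$ is analytic.

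At $\epsilon=0$ only the terms in which $e$ divides every $m_i$ survive, and only the part of $T_{m_i}$ of degree $2+2m_i/e$ contributes. By \eqref{eq:trace} these parts are the coefficients of $\kappa x_1x_2\Sh(x_1^2t^e)\Sh(x_2^2t^e)$. The formula now follows from \eqref{eq:logS}.
\end{proof}

\section{Isospectrality in Dehn surgery space}\label{sec:iso}

\subsection{Matching Relations}

The next proposition is the main step. It turns equalities of length functions into a conjugacy which respects cusps.

\begin{prop}\label{prop:match}
Let $\Delta$ and $\Delta'$ be deformed lattices, and let $\gamma$ be a family in $\Delta$ as in Definition~\ref{def:family}. Suppose that for each $x\in\Lambda$ with $\gamma(x)$ loxodromic we are given a loxodromic $g'(x)\in\Delta'$ with the same length function. Then there are such an $x$ and an $A\in\GG$ for which
\begin{enumerate}
\item $\gamma(x)=A\,g'(x)^{\pm1}A^{-1}$;
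\item the copy $A\cdot\VV(\Delta')$ contains $V_1$ and $V_2$, and is invariant under a finite index subgroup of $\exp\Lambda_2$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix $b\in\Lambda$ such that $b_1^2,\bar b_1^2,b_2^2,\bar b_2^2$ are distinct. We consider the points $x=Jb+u$, where $u\in\Lambda$ is fixed and the integer $J$ tends to infinity. Let $\mathcal L$ be the group of the sixteen maps $(x_1,x_2)\mapsto(L_1x_1,L_2x_2)$ in which each $L_j$ is one of $y\mapsto\pm y$, $y\mapsto\pm\bar y$.

\medskip\noindent{\em Step 1: the element $g'(x)$ also has two long excursions.}
We claim that there is a finite set of families in $\Delta'$, independent of $u$, with the following property. For each $u$, every sequence of integers $J\to\infty$ has a subsequence along which $g'(x)$ is conjugate in $\Delta'$ to $\gamma'(x')$. Here $\gamma'$ is a fixed family from the finite set, $x'$ lies in its lattice, and $x'/J\to Lb$ for some $L\in\mathcal L$.

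At $t=0$ the common length of $\gamma(x)$ and $g'(x)$ is
\begin{equation}\label{eq:total}
4\log J+2\log|\kappa b_1b_2|+o(1).
\end{equation}
Decompose $g'(x)$ by Lemma~\ref{lem:excursion}. Then $m=O(\log J)$. We can write
\[q_i(t)=\mu_it^{e_i}(1+O(t)),\qquad \mu_i=O(\|X_i\|^2),\]
with uniform constants, where $e_i\geq e$ is the order of the cusp of $X_i$. If $q_i=0$ we take $\mu_i=0$ and $e_i=e$. Let $t_J>0$ be the largest number such that $J^2t_J^e\leq1$ and $|\mu_i|t_J^{e_i}\leq1$ for all $i$.

For $0\leq t\leq t_J$ we have $m\sqrt t=o(1)$. In this range the indices with $\|X_i\|\leq\sqrt J$ contribute $O(m/J)=o(1)$ to the sum in Lemma~\ref{lem:excursion}(2). By \eqref{eq:total} and Lemma~\ref{lem:excursion}(1), the number of other indices is bounded. Pass to a subsequence along which their number and their cusps are constant and
\[J^2t_J^e\to\theta,\qquad\mu_it_J^{e_i}\to\eta_i.\]
By the choice of $t_J$, at least one of these limits has modulus one.

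Take $r_0>0$ small. For large $J$, both $\gamma(x)$ and $g'(x)$ are loxodromic throughout $0\leq t\leq r_0t_J$, by \eqref{eq:trace} and Lemma~\ref{lem:excursion}(2). Their lengths are analytic on this interval, and so agree on all of it. Put $t=rt_J$, subtract the length at $t=0$, and let $J\to\infty$. Using \eqref{eq:trace} on the left and Lemma~\ref{lem:excursion}(2) on the right, we obtain
\[\prod_{j=1}^2\Sh(\theta b_j^2r^e)\,\Sh(\theta\bar b_j^2r^e)=\prod_i\Sh(\eta_ir^{e_i})\,\Sh(\bar\eta_ir^{e_i})\]
for $0\leq r\leq r_0$. Both sides are entire, so this holds for all $r\in\C$.

If $\eta\neq0$, the number of zeros of $\Sh(\eta r^k)$ in $|r|\leq s$ grows like $s^{k/2}$. Counting zeros shows that $\theta\neq0$, and that $\eta_i=0$ whenever $e_i>e$. By \eqref{eq:logS}, the numbers $\eta_i,\bar\eta_i$ have the same power sums as the four numbers $\theta b_j^2,\theta\bar b_j^2$. Hence exactly two of the $\eta_i$ are non-zero. Call the corresponding peripheral elements $Y_1$ and $Y_2$. Their cusps have order $e$, so each $Y_j$ is a cusp vector multiplied by a series with some constant term $x_j'$, and the corresponding $\mu_i$ is $(x_j')^2$. We may number them so that $(x_j'/J)^2$ tends to $b_j^2$ or $\bar b_j^2$. Along a further subsequence, $x'/J\to Lb$ with $L\in\mathcal L$.

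Each of these two indices has $d_i\geq2\log J-K'$ for large $J$, with $K'$ independent of $u$. By \eqref{eq:total}, the sum of the remaining $d_i$ is eventually bounded by a constant independent of $u$. This bounds both $m$ and the remaining $\|X_i\|$. So $g'(x)$ is conjugate to
\[f\exp(Y_2)f'\exp(Y_1)=\exp(f\cdot Y_2)\,ff'\exp(Y_1),\]
with $f,f'$ in a finite set independent of $u$. We may take them constant along the subsequence. The trace at $t=0$ has size $J^2$ while $x'=O(J)$, so the coefficient of $x_1'x_2'$ in it is non-zero. Thus these data define a family, and the claim is proved.

\medskip\noindent{\em Step 2: the exponents are related by an affine map.}
By a diagonal argument, one subsequence of integers $J$ serves for all $u\in\Lambda$. Each $u$ then determines a pair $(\gamma',L)$ from a finite set. So one pair occurs for all $u$ in a set $E\subset\Lambda$ which is Zariski dense in $\C^2=\R^4$. Fix this pair, and let $\Lambda'$ be the lattice of $\gamma'$.

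Let $\mathbf F=(F_1,\dots,F_4)$ and $\mathbf F'$ be the maps given by Lemma~\ref{lem:taylor} for $\gamma$ and $\gamma'$. For $u\in E$ and large $J$,
\[\mathbf F(x/J,1/J)=\mathbf F'(x'/J,1/J).\]
The maps $\mathbf F(\cdot,0)$ and $\mathbf F'(\cdot,0)$ are equal and invariant under $L$. Their Jacobian at $Lb$ is a non-zero multiple of the Vandermonde determinant of $b_1^2,\bar b_1^2,b_2^2,\bar b_2^2$. By the implicit function theorem, the solutions of $\mathbf F(y,\epsilon)=\mathbf F'(y',\epsilon)$ near $(y,y',\epsilon)=(b,Lb,0)$ are given by $y'=Ly+\epsilon\Psi(y,\epsilon)$, with $\Psi$ analytic. Put $\beta=\Psi(b,0)$. Then for each $u\in E$
\begin{equation}\label{eq:affine}
x'-Lx\to\beta\qquad\text{as }J\to\infty.
\end{equation}
Subtracting two instances of \eqref{eq:affine} shows that $L(u-\tilde u)$ is a limit of points of $\Lambda'$, and so lies in $\Lambda'$, for all $u,\tilde u\in E$. These differences span $\R^4$. Hence $\nu L\Lambda\subset\Lambda'$ for some integer $\nu\geq1$. The left side of \eqref{eq:affine} now lies in the discrete set $\nu^{-1}\Lambda'$, so it equals $\beta$ for large $J$.

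Let $D$ be the set of $x\in\Lambda$ for which $\gamma(x)$ is loxodromic, $Lx+\beta\in\Lambda'$, and $g'(x)$ is conjugate in $\Delta'$ to $\gamma'(Lx+\beta)$. For each $u\in E$ it contains infinitely many points of the line $u+\R b$. Its Zariski closure therefore contains $E$, and so $D$ is Zariski dense in $\R^4$.

\medskip\noindent{\em Step 3: the traces agree.}
Write $\tr\gamma'(Lx+\beta)=\sum T_m'(x)t^m$, and put
\[P_\pm=(T_0\pm2)(\overline{T_0}\pm2),\qquad P_\pm'=(T_0'\pm2)(\overline{T_0'}\pm2).\]
We regard these as polynomials in four independent variables $x_1,\bar x_1,x_2,\bar x_2$. The polynomial $T_0$ has degree one in each of two variables, and $\overline{T_0}$ involves only the other two. The same is true of $T_0'$. So $P_+$ and $P_-$ are non-constant, square-free and coprime, and so are $P_+'$ and $P_-'$.

By \eqref{eq:length} we have $\sqrt{P_+}+\sqrt{P_-}=\sqrt{P_+'}+\sqrt{P_-'}$ on $D$. The product of the expressions $\pm\sqrt{P_+}\pm\sqrt{P_-}\pm\sqrt{P_+'}\pm\sqrt{P_-'}$ over all signs is a polynomial which vanishes on $D$. Hence one of them is zero in an algebraic closure of the field of rational functions. Square roots of elements in distinct square classes are linearly independent over that field. So the four terms cancel in pairs, and $\{P_+,P_-\}=\{P_+',P_-'\}$.

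Changing the sign of the lift of $\gamma'$ if necessary, we have $P_\pm=P_\pm'$. Then $T_0',\overline{T_0'}$ have the same sum and product as $T_0,\overline{T_0}$. So $T_0'$ is $T_0$ or $\overline{T_0}$. In the second case we conjugate $\Delta'$ and all primed matrices by $\sigma$. We may therefore assume that $T_0'=T_0$.

Suppose that $T_m'\neq T_m$ for some $m$. Take the least such $m$ and put $P=T_m'-T_m$. Comparing the coefficients of $t^m$ in the two length functions gives $\re\big(P/\sqrt{T_0^2-4}\big)=0$ on $D$. Therefore
\[P^2\big(\overline{T_0}^2-4\big)=\overline P^2\big(T_0^2-4\big)\]
as polynomials. An irreducible factor of $T_0-2$ has even multiplicity on the left and odd multiplicity on the right, which is absurd. Hence $\tr\gamma(x)=\tr\gamma'(Lx+\beta)$ in $\OO$ for all $x\in\C^2$.

\medskip\noindent{\em Step 4: the conjugacy.}
Fix $x^0\in D$, and put $g=\gamma(x^0)$ and $g'=\gamma'(Lx^0+\beta)$. Applied at $x^0+x$, Step 3 says that
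\[\tr\big(\exp(z_1V_1)\exp(z_2V_2)\,g\big)=\tr\big(\exp(z_1'V_1')\exp(z_2'V_2')\,g'\big).\]
Here $V_j'\in\VV(\Delta')$, the series $z_j$ and $z_j'$ are real linear in $x_j$, and $\exp(z_2'V_2')\in\Delta'$ when $x_2\in\nu\Lambda_2$.

At $x=0$ we get $\tr g=\tr g'$, which is non-zero. The quadratic terms in $x_j$ alone give $z_j^2t^e\tr g=(z_j')^2t^e\tr g'$. So $z_j'=\pm z_j$, and after changing the sign of $V_j'$ we may assume that $z_j'=z_j$. The linear and mixed terms now give
\begin{equation}\label{eq:four}
\tr(V_jg)=\tr(V_j'g'),\qquad\tr(V_1V_2g)=\tr(V_1'V_2'g').
\end{equation}

The eigenvalues of $g(0)$ are distinct. So after conjugating $\Delta$ and $\Delta'$ in $\PSL_2(\OO)$ we have $g=g'=\diag(\lambda,\lambda^{-1})$. Write
\[V_j=\begin{pmatrix}a_j&p_j\\ s_j&-a_j\end{pmatrix},\qquad V_j'=\begin{pmatrix}a_j'&p_j'\\ s_j'&-a_j'\end{pmatrix}.\]
The off-diagonal entries are units, because a loxodromic element of a lattice fixes no cusp. By \eqref{eq:four} we have $a_j=a_j'$, and then $V_j^2=(V_j')^2$ gives $p_js_j=p_j's_j'$. By \eqref{eq:four} again, $\lambda p_1s_2$ and $\lambda^{-1}s_1p_2$ have the same sum as their primed counterparts. They also have the same product. So there are two cases.

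If $p_1s_2=p_1's_2'$, conjugate $\Delta'$ by a diagonal matrix to arrange that $p_1'=p_1$. This is possible because units of $\OO$ are squares. Then $V_1'=V_1$ and $V_2'=V_2$.

Otherwise $p_1s_2=\lambda^{-2}s_1'p_2'$. Conjugate $\Delta'$ by $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. This takes $(g')^{-1}$ to $g$, and takes $-V_j'$ to the transpose $(V_j')^{\mathsf T}$. So $(V_1')^{\mathsf T}$ and $g\cdot(V_2')^{\mathsf T}$ are cusp vectors of the new group. They have the same diagonal entries as $V_1$ and $V_2$, and they satisfy the equation of the first case. A diagonal conjugation takes them to $V_1$ and $V_2$.

In both cases we obtain $A\in\GG$ such that $g=A\,g'(x^0)^{\pm1}A^{-1}$ and $V_1,V_2\in A\cdot\VV(\Delta')$. Moreover $A\Delta'A^{-1}$ contains $\exp(z_2(x_2)V_2)$ for all $x_2\in\nu\Lambda_2$. This proves the proposition.
\end{proof}

\subsection{Covering Relations}

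Fix $V_1,V_2\in\VV(\Delta)$ which are apart, and fix $\Lambda_1,\Lambda_2$ as in Definition~\ref{def:family}. Consider the copies of $\VV(\Delta')$ which satisfy Proposition~\ref{prop:match}(2). Let $\KK$ be the set of all their translates by $\exp\Lambda_2$. By Lemma~\ref{lem:pairs} the set $\KK$ is finite, and it does not depend on $h$.

In the situation of Proposition~\ref{prop:match}, put $p=\exp(z_2(x_2)V_2)$. The copy $A\cdot\VV(\Delta')$ is invariant under $\gamma(x)$, so it contains $\gamma(x)\cdot V_1=ph\cdot V_1$. Therefore
\begin{equation}\label{eq:K}
h\cdot V_1\in p^{-1}A\cdot\VV(\Delta'),\qquad\text{and this copy belongs to }\KK.
\end{equation}

\begin{prop}\label{prop:comm}
Suppose that $\VV(\Delta)$ is non-empty and that every length function of $\Delta$ is a length function of $\Delta'$. Then $\VV(\Delta)=\VV(A\Delta'A^{-1})$ for some $A\in\GG$. In particular, $\Delta$ and $A\Delta'A^{-1}$ have finite index in the stabilizer $\hD$ of $\VV(\Delta)$.
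\end{prop}

\begin{proof}
Proposition~\ref{prop:match} applies to every $h\in\Delta$ with $h\cdot V_1\neq\pm V_2$. By \eqref{eq:K}, the members of $\KK$ cover all but at most two elements of $\Delta\cdot V_1$. Now apply Lemma~\ref{lem:cover} and Lemma~\ref{lem:pairs}(2).
\end{proof}

To compare multiplicities we need elements whose length functions are shared only for the obvious reason. Let $\VV=\VV(\Delta)$ be non-empty, and let $\hD$ and $\Delta^+$ be as in Lemma~\ref{lem:pairs}. Call a loxodromic $g\in\Delta^+$ {\em solitary} if every element of $\Delta^+$ with the same length function is conjugate in $\hD$ to $g$ or $g^{-1}$.

\begin{lemma}\label{lem:solitary}
Let $\Delta_0\subset\Delta^+$ be a finite index normal subgroup of $\hD$. Then every coset of $\Delta_0$ in $\Delta^+$ contains a solitary element.
\end{lemma}

\begin{proof}
Form $\KK$ with $\Delta^+$ in the roles of both $\Delta$ and $\Delta'$, taking $\Lambda_1$ and $\Lambda_2$ to be peripheral lattices of $\Delta_0$. As $h$ runs over the given coset, $h\cdot V_1$ runs over an orbit of $\Delta_0$. Since $\VV(\Delta_0)=\VV$, Lemma~\ref{lem:cover} lets us choose $h$ so that $h\cdot V_1\neq\pm V_2$ and $h\cdot V_1$ lies in no member of $\KK$ other than $\VV$.

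All the elements $\gamma(x)$, $x\in\Lambda$, of the resulting family lie in the given coset. Suppose that none is solitary. For each loxodromic $\gamma(x)$ choose $g'(x)\in\Delta^+$ which has the same length function but is not conjugate in $\hD$ to $\gamma(x)^{\pm1}$. Let $x$ and $A$ be given by Proposition~\ref{prop:match}. By \eqref{eq:K} and the choice of $h$ we have $p^{-1}A\cdot\VV=\VV$. So $A\in\hD$, which contradicts the choice of $g'(x)$.
\end{proof}

\begin{prop}\label{prop:gassmann}
Let $\Delta$ and $\Delta'$ be torsion-free deformed lattices with $\VV(\Delta)=\VV(\Delta')\neq\emptyset$ and $W_\Delta=W_{\Delta'}$. Then every element of $\hD$ has as many fixed points on $\hD/\Delta$ as on $\hD/\Delta'$.
\end{prop}

\begin{proof}
Elements outside $\Delta^+$ have no fixed points on either set. Both actions factor through $\hD/\Delta_0$ for a finite index normal subgroup $\Delta_0\subset\Delta\cap\Delta'$. By Lemma~\ref{lem:solitary} it is enough to consider a solitary element $g$.

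Let $Z$ be the centralizer of $g$ in $\hD$. At $t=0$ it acts on the axis of $g$ by a discrete group of translations, with finite kernel. So there is $\tau>0$ such that each infinite cyclic subgroup $\langle k\rangle$ of $Z$ has index $\ell_k(0)/\tau$.

Send a fixed point $a\Delta$ of $g$ to the $\Delta$-conjugacy class of $a^{-1}ga$. The image of this map is the set of classes of $\Delta$ which are conjugate to $g$ in $\hD$, and its fibres are the orbits of $Z$. The stabilizer of $a\Delta$ in $Z$ is generated by the primitive root of $g$ in $a\Delta a^{-1}$. So the sum of the primitive lengths of these classes is $\tau$ times the number of fixed points of $g$.

The same count applies to $g^{-1}$, and $w$ is invariant under inversion and under conjugation by isometries. As $g$ is solitary, it follows that
\[W_\Delta(\ell_g)=\iota\,\tau\,w(g(0))\cdot\#\{\text{fixed points of $g$ on }\hD/\Delta\},\]
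where $\iota=1$ if $g$ is conjugate to $g^{-1}$ in $\hD$, and $\iota=2$ otherwise. The same formula holds for $\Delta'$, with the same positive factor.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:main} and~\ref{thm:sets}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that the theorem fails for $v$. Then there are pairwise distinct isospectral pairs $(N_n,N_n')$ of volume at most $v$ such that the $n$th pair is not a Sunada pair for any group of order at most $n$. After passing to a subsequence, $W_{N_n}=W_{N_n'}$ for a fixed choice of $w$, and both sequences are as in \S\ref{sec:filling}. Some cusp is filled, because the pairs are distinct.

Let $\Delta$ and $\Delta'$ be the deformed lattices of \S\ref{sec:setup}, and let $e$ be the least order of a cusp of either. By Proposition~\ref{prop:deform}, $e$ is finite and $W_\Delta=W_{\Delta'}$. The terms of these sums are positive, so $\Delta$ and $\Delta'$ have the same set of length functions. By symmetry we may assume that $\Delta$ has a cusp of order $e$. Proposition~\ref{prop:comm} then gives $A$ and $\hD$. Let $\Delta_0$ be a finite index normal subgroup of $\hD$ contained in $\Delta$ and in $A\Delta'A^{-1}$. By Proposition~\ref{prop:gassmann}, the images of these two groups in $G=\hD/\Delta_0$ are almost conjugate.

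For large $n$ let $\hat\rho_n$ be given by Proposition~\ref{prop:specialize}. The group $G_n=\hat\rho_n(\hD)/\hat\rho_n(\Delta_0)$ is a quotient of $G$, and it acts by isometries on $\widetilde N_n=\HH^3/\hat\rho_n(\Delta_0)$. The images of $\Delta$ and $A\Delta'A^{-1}$ in $G_n$ act freely, with quotients $N_n$ and $N_n'$. They are almost conjugate, because their permutation representations are obtained from those of $G$ by taking the invariants of the kernel of $G\to G_n$. So $(N_n,N_n')$ is a Sunada pair for a group of order at most $|G|$. For large $n$ this is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sets}]
Given infinitely many incommensurable pairs, form $\Delta$ and $\Delta'$ in the same way. By parts (1) and (2) of Proposition~\ref{prop:deform}, Proposition~\ref{prop:comm} applies. Proposition~\ref{prop:specialize} then shows that $N_n$ and $N_n'$ are commensurable for large $n$, a contradiction.
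\end{proof}

\section{Spectral Rigidity and Examples}\label{sec:examples}

\subsection{Manifolds without hidden symmetries}

\begin{lemma}\label{lem:two}
Let $H$ and $H'$ be almost conjugate in $G$. If $H$ is normal in a subgroup of index at most two, then $H$ and $H'$ are conjugate.
\end{lemma}

\begin{proof}
The group $H$ has at most two conjugates, and every element of $H'$ lies in one of them. No group is a union of two proper subgroups, so $H'$ lies in a single conjugate. Finally $|H|=|H'|$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The Laplace spectrum determines the volume, so Theorem~\ref{thm:main} applies. With finitely many exceptions, $N=\widetilde N/H$ and $N'=\widetilde N/H'$ are a Sunada pair. Each eigenspace of $p$-forms on $\widetilde N$ is a representation of $G$. By Frobenius reciprocity its $H$-invariants and $H'$-invariants have the same dimension, which gives (1). If $N$ has no hidden symmetries, then $H$ is normal in the orientation preserving subgroup of $G$, and Lemma~\ref{lem:two} gives (2).
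\end{proof}

\subsection{Surgeries on knots}

\begin{proof}[Proof of Theorem~\ref{thm:knots}]
Suppose that there are distinct slopes $r_n$ such that $N_n=M(r_n)$ has the same Laplace spectrum as a non-isometric $N_n'$. Both volumes are less than that of $M$. As in the proof of Theorem~\ref{thm:main} we obtain $\Delta\cong\pi_1(M)$ and $A\Delta'A^{-1}$. They have the same non-empty set $\VV$ of cusp vectors, and their images in $\hD/\Delta_0$ are almost conjugate.

Let $V\in\VV$, and let $\Lambda\subset\OO V$ be its peripheral lattice in $\Delta$. Since $M$ has one cusp, $\Delta$ is transitive on $\VV/\pm$. So each element of $\Delta^+$ has the form $gp$ with $g\in\Delta$ and $p\cdot V=\pm V$. Such a $p$ acts on $\OO V$ by $\pm1$, and so normalizes $\exp\Lambda$. Hence the conjugates of $\exp\Lambda$ under $\Delta^+$ are its conjugates under $\Delta$. By hypothesis these generate $\Delta$, so $\Delta$ is normal in $\Delta^+$.

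By Lemma~\ref{lem:two}, $\Delta$ and $A\Delta'A^{-1}$ are conjugate in $\hD$. By Proposition~\ref{prop:specialize}, $N_n$ and $N_n'$ are isometric for large $n$, a contradiction.
\end{proof}

\subsection{Sunada pairs of bounded volume}

Garoufalidis and Reid \cite{GR} constructed non-isometric 1-cusped manifolds $M_1$ and $M_2$ which cover a 1-cusped manifold $M$ and correspond to almost conjugate subgroups $H_1,H_2$ of a finite quotient $G$ of $\pi_1(M)$. The actions on $G/H_1$ and $G/H_2$ have the same kernel, so we may take them to be faithful. The peripheral subgroup of $M$ is abelian and acts transitively on $G/H_i$. So any peripheral element with a fixed point acts trivially. It follows that $M_1$ and $M_2$ have the same peripheral subgroup, and that it maps trivially to $G$.

Fill $M_1$ and $M_2$ along the same long slope $r$ in this subgroup. The map to $G$ factors through the corresponding orbifold filling of $M$, so $M_1(r)$ and $M_2(r)$ are a Sunada pair. They are not isometric, since removing the shortest geodesic recovers $M_1$ and $M_2$. Thus the conclusion of Theorem~\ref{thm:main} cannot be improved to isometry, and Theorem~\ref{thm:knots} fails for general 1-cusped manifolds.

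Two problems are left by the use of compactness.

\medskip
\noindent{\bf Question:} {\em (1) Can the exceptional pairs in Theorem~\ref{thm:main} be bounded effectively, for instance by an explicit lower bound for their systoles in terms of $v$?}

\medskip
\noindent{\em (2) Is every isospectral pair of non-arithmetic hyperbolic 3-manifolds a Sunada pair?}

\end{document}
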